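\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=2cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Mp{\mathrm{Mp}}
\newcommand\OO{\mathrm{O}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\N{\mathrm{N}}
\newcommand\A{\mathbb{A}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\Q{\mathbb{Q}}
\newcommand\V{\mathbb{V}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fe{\mathfrak{e}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
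\newcommand\fq{\mathfrak{q}}
\newcommand\DD{\mathcal{D}}
\newcommand\FF{\mathcal{F}}
\newcommand\HH{\mathcal{H}}
\newcommand\NN{\mathcal{N}}
\newcommand\TT{\mathcal{T}}
\newcommand\sG{\mathsf{G}}

\title[Quadratic twists and totally geodesic cycles]{Nonvanishing of quadratic twists on $\SO_{2n+1}$\\ and the homology of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Waldspurger's theorem on the nonvanishing of quadratic twists holds, in every rank, for almost all automorphic representations of large prime level of an anisotropic odd special orthogonal group. We then determine how much of the homology of a congruence hyperbolic manifold of dimension $2n\ge4$ is carried by totally geodesic submanifolds. In the covers of large prime level the proportion tends to $1$ if $n$ is odd. If $n$ is even and the base has level one, it tends to $3/4$, the missing quarter being due to root numbers.
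\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Waldspurger's description \cite{w} of the automorphic spectrum of $\Mp_2$ rests on an analytic fact. If a cuspidal representation of $\mathrm{PGL}_2=\SO_3$ has a quadratic twist with root number $+1$, then it has a quadratic twist with nonzero central $L$-value, and hence with nonzero theta lift to $\Mp_2$. Other proofs, and the companion statement for central derivatives, are given in \cite{bfh,mm,fh}. When Gan and Ichino \cite{gi} extended the description to $\Mp_{2n}$, they singled out the analogous fact for $\SO_{2n+1}$ as a hard open problem, and designed their argument to avoid it. The classical approach is to average over the twist, but for $L$-functions of large degree the conductor grows too quickly. Even with all Dirichlet characters allowed, degree $4$ was reached only by Radziwi{\l}{\l} and Yang \cite{ry}. For recent work in which the representation varies, see \cite{bd} on Siegel modular forms and \cite{so} on definite $\SO(n+1)\times\SO(n)$.

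The problem also has a geometric side. Bergeron, Millson and M{\oe}glin \cite{bmm} showed that totally geodesic submanifolds span the cohomology of a compact congruence hyperbolic $p$-manifold of simple type in degrees less than $p/3$. When $p=2n$, however, almost all of the cohomology of a deep congruence cover lies in degree $n$. They conjectured that such submanifolds fail to span there. As we shall see, this degree is governed by the central values of quadratic twists.

In this paper we solve the nonvanishing problem for a set of representations of density one, in every rank, and we use the solution to answer the geometric question asymptotically. We do not solve the problem for each individual representation, and we treat only anisotropic groups.

\subsection{Nonvanishing of quadratic twists}

Let $F$ be a number field with ad\`ele ring $\A$. Let $V$ be an anisotropic quadratic space over $F$ of dimension $2n+1\ge3$, for instance any space which is definite at one real place. Put $G=\SO(V)$ and let $\nu$ be the spinor norm. For an automorphic representation $\pi$ of $G(\A)$ and a quadratic Hecke character $\chi$, we write $\pi\otimes\chi$ for $\pi\otimes(\chi\circ\nu)$. We write $L(s,\pi)$ for the complete standard $L$-function, which has degree $2n$.

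Fix a compact open subgroup $K=\prod_vK_v$ of $G(\A_f)$, and call $v$ \emph{good} if $K_v$ is hyperspecial. For a good prime $\fq$ of norm $q$, put
\[
 \sG=\SO_{2n+1}(\F_q),\qquad I=\#\sG,\qquad K(\fq)=\ker(K\to\sG).
\]
Fix also a set $\Omega$ of irreducible unitary representations of $G(F_\infty)$ with bounded infinitesimal characters. They need not be cohomological or tempered. Let $\FF(\fq)$ be the set of irreducible automorphic representations $\pi$ with $\pi_\infty\in\Omega$ and $\pi_f^{K(\fq)}\neq0$. If $\pi$ occurs with multiplicity $m(\pi)$, we give it the weight
\[
 w(\pi)=m(\pi)\dim\pi_f^{K(\fq)}.
\]
The total weight of $\FF(\fq)$ is $O(I)$. It is of exact order $I$ if $\Omega$ is large enough or contains a discrete series representation.

\begin{thm}\label{t:twist}
Fix $\kappa>0$ and a finite set $\Sigma$ of places. As $q\to\infty$, every $\pi\in\FF(\fq)$ outside a subset of weight $o(I)$ has the following property. For any quadratic characters $\eta_v$ of $F_v^\times$ $(v\in\Sigma)$ and any $a\in\{0,1\}$, there is a quadratic Hecke character $\chi$ such that
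\begin{itemize}
\item $\chi_v=\eta_v$ for $v\in\Sigma$;
\item the conductor of $\chi$ is $\fq^a$ times an ideal prime to $\fq$ of norm at most $q^\kappa$;
\item $L(s,\pi\otimes\chi)$ is entire and vanishes to order at most $1$ at $s=\frac12$.
\end{itemize}
\end{thm}

\begin{cor}\label{c:wald}
Every $\pi\in\FF(\fq)$ outside a subset of weight $o(I)$ has the following properties. If some quadratic twist of $\pi$ has root number $+1$, then some quadratic twist has nonzero central value and nonzero cuspidal theta lift to $\Mp_{2n}(\A)$. If some quadratic twist has root number $-1$, then some quadratic twist has a simple central zero.
\end{cor}

\subsection{Totally geodesic cycles}\label{ss:intro-geo}

Suppose now that $n\ge2$ and that $F\ne\Q$ is totally real. Suppose that $V$ has signature $(2n,1)$ at a real place $v_0$ and is positive definite at the others. Let $K_\infty$ be a maximal compact subgroup of $G(F_\infty)$. Then
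\[
 X_K=G(F)\backslash G(\A)/K_\infty^0K
\]
is a finite union of closed oriented hyperbolic orbifolds of dimension $2n$. It is a manifold if $K$ is neat, and $X_{K(\fq)}$ is a manifold for large $q$. A \emph{geodesic cycle} is a totally geodesic immersion of a closed connected oriented $n$-manifold. Put
\[
 r(K)=\frac{\dim(\text{span of the geodesic cycles in }H_n(X_K,\Q))}{\dim H_n(X_K,\Q)}.
\]

\begin{thm}\label{t:geo}
\begin{enumerate}
\item If $n$ is odd, then $r(K(\fq))\to1$ as $q\to\infty$.
\item If $n$ is even and every finite place is good, then $r(K(\fq))\to\frac34$ as $q\to\infty$.
\item For any $n\ge2$, there are compact open subgroups $K_1\supset K_2\supset\cdots$ with trivial intersection such that $r(K_i)\to1$.
\end{enumerate}
\end{thm}

Pairs $(V,K)$ as in (2) exist for every even $n$ over every real quadratic field, since the even Clifford algebra then has the same invariant at the two real places. For these manifolds, (2) proves the conjecture of \cite{bmm} in a quantitative form. By (1), any failure to span in dimension $2$ modulo $4$ is confined to a vanishing proportion of the homology.

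\subsection{Idea of the proof}

For a typical $\pi\in\FF(\fq)$, the conductor of $L(s,\pi)$ is about $q^{2n}$. After averaging over twists of small conductor, we must therefore control Dirichlet polynomials of length slightly more than $q^n$. We prove that the Hecke eigenvalues of the family are essentially orthogonal up to length $q^{n+1/2}$ (Proposition \ref{p:orth}).

As in the method of Sarnak and Xue \cite{sx}, this reduces to a counting problem, here for pairs of elements of $G(F)$ which are congruent modulo $\fq$. We replace each element by its graph, a Lagrangian subspace of the doubled space of Piatetski-Shapiro and Rallis \cite{gpsr}. By positivity, the count is bounded by its average over the automorphic quotient of the doubled group. That average can be unfolded in the manner of Siegel \cite{si} and Rogers \cite{ro}.

Theorem \ref{t:geo} follows by combining Theorem \ref{t:twist} with the theory of Kudla and Millson \cite{km} and a computation of root numbers at $\fq$. We do not use the endoscopic classification.

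\subsection*{Notation}
Quadratic characters may be trivial. We write $[H]=H(F)\backslash H(\A)$ and fix a nontrivial character $\psi$ of $F\backslash\A$. For a function $R$ on $\FF(\fq)$ we put
\[
 \|R\|^2=I^{-1}\sum_{\pi\in\FF(\fq)}w(\pi)|R(\pi)|^2.
\]
Implied constants may depend on $F,V,K,\Omega,\kappa$ and on a small $\varepsilon>0$, but never on $\fq$ or $\pi$.

\section{\textbf{Some results on standard $L$-functions}}

In this section we collect what we need from the doubling method.

\subsection{Local factors}\label{ss:local}

We use the local factors of Lapid and Rallis \cite{lr}; see also \cite{gs,y}. The $\gamma$-factor is multiplicative under parabolic induction, and for generic representations it agrees with the $\gamma$-factor of the local lift to $\GL_{2n}$. The $L$- and $\epsilon$-factors are derived from it through the Langlands classification. At archimedean places they are the factors of the Langlands parameter.

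For a quadratic character $\eta$ of $F_v^\times$, put $e(\pi_v,\eta)=\eta(-1)^n\epsilon(\frac12,\pi_v\otimes\eta,\psi_v)$. Then
\begin{equation}\label{e:sign}
 \epsilon(\tfrac12,\pi\otimes\chi)=\prod_ve(\pi_v,\chi_v).
\end{equation}
If $v$ is good and $\pi_v$ is unramified, then $\pi_v\otimes\eta$ has the factors of a parameter $\bigoplus_{i=1}^n(\eta|\cdot|^{s_i}\oplus\eta|\cdot|^{-s_i})$. In particular $e(\pi_v,\eta)=1$.

Let $v$ be finite. The irreducible unitary representations with a vector fixed by a given compact open subgroup have cuspidal supports in a bounded subset of finitely many Bernstein components. By multiplicativity their conductors are bounded, and $L(s,\pi_v)^{-1}$ is a polynomial in $q_v^{-s}$ with constant term $1$, bounded degree and bounded coefficients.

\subsection{Hecke operators}

We call a finite set $S$ of places \emph{admissible} if it contains the archimedean and dyadic places and
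\begin{itemize}
\item the ring $\mathcal O_S$ of $S$-integers is principal, and $\psi_v$ has order zero for $v\notin S$;
\item $V$ has a self-dual $\mathcal O_S$-lattice $L$ with $K_v=\SO(L_v)$ for $v\notin S$;
\item $G(\A)=G(F)G(F_S)K^S$.
\end{itemize}
Every sufficiently large $S$ is admissible.

For $g\in G(\A^S)$, let $\fa(g)$ be the index ideal of $L\cap gL$ in $L$. Let $T(\fa)$ be the characteristic function of $\{g\mid\fa(g)=\fa\}$. If $\pi$ is unramified at the primes dividing $\fa$, write $t_\pi(\fa)\N\fa^{n-1/2}$ for the eigenvalue of $T(\fa)$ and $\lambda_\pi(\fa)$ for the Dirichlet coefficient of $L(s,\pi)$. The unramified doubling integral \cite{gpsr,lr} gives
\begin{equation}\label{e:hecke}
 \lambda_\pi(\fa)=\sum_{\fa=\fb\fe^2}b(\fe)t_\pi(\fb),\qquad\text{where}\quad
 \sum_\fe b(\fe)\N\fe^{-u}=\prod_{j=1}^n\zeta^S(u+2j-1).
\end{equation}
Applied to the trivial representation, with $p=\N\fp$, this reads
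\[
 \sum_{k\ge0}\deg T(\fp^k)x^k=\prod_{i=0}^{n-1}\frac{1+p^ix}{1-p^{n+i}x}.
\]
Hence
\begin{equation}\label{e:triv}
 \deg T(\fa)\ll\N\fa^{2n-1+\varepsilon},\qquad \lambda_\pi(\fa)\ll\N\fa^n.
\end{equation}

\subsection{Theta lifts}

The function $L(s,\pi)$ satisfies $L(s,\pi)=\epsilon(s,\pi)L(1-s,\pi)$ by \cite{lr}, and it is meromorphic of finite order by \cite{gl}. For an irreducible subrepresentation $\pi$ of the space $\mathcal A(G)$ of automorphic forms, let $\Theta_j(\pi)$ be the span of the functions
\[
 g\longmapsto\int_{[G]}\theta(g,h;f)\varphi(h)\,dh,\qquad f\in\mathcal S(V(\A)^j),\ \varphi\in\pi,
\]
on $\Mp_{2j}(\A)$. It is the sum of the theta lifts of the automorphic extensions of $\pi$ to $\OO(V)(\A)$. We shall use the following consequence of the Rallis inner product formula.

\begin{thm}[Yamana \cite{y}; see also \cite{gqt}]\label{t:yam}
Suppose that $\Theta_j(\pi)=0$ for all $j<n$. Then $L(s,\pi)$ is entire and $\Theta_n(\pi)$ is cuspidal. Moreover, $\Theta_n(\pi)\ne0$ if and only if $L(\frac12,\pi)\ne0$.
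\end{thm}

\begin{lem}\label{l:entire}
Suppose that $\chi$ is ramified at a good place $v$ where $\pi$ is unramified. Then $\Theta_j(\pi\otimes\chi)=0$ for $j<n$, and $L(s,\pi\otimes\chi)$ is entire and bounded in vertical strips.
\end{lem}

\begin{proof}
By Kudla's theorem \cite{ku}, a constituent of a principal series of $G(F_v)$ which occurs in the theta correspondence with $\Mp_{2j}$, $j<n$, has an unramified character in its cuspidal support. This is not the case for $\pi_v\otimes\chi_v$. Now apply Theorem \ref{t:yam} and the Phragm\'en--Lindel\"of principle.
\end{proof}

\section{\textbf{Root numbers at the varying prime}}

In this section we describe the local factors at $\fq$ of a typical member of $\FF(\fq)$. We assume that $q$ is large.

\subsection{Regular types}

The conjugacy classes of maximal tori $T\subset\sG$ correspond to the conjugacy classes of the Weyl group $W$. We write $W_T$ for the centralizer of an element of the class of $T$. We have
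\[
 T\cong\prod_i\GL_1(\F_{q^{a_i}})\times\prod_{k=1}^l\mathrm U_1(\F_{q^{b_k}}),\qquad\sum a_i+\sum b_k=n.
\]
Put $\sgn T=(-1)^l$; this is the value of a nontrivial character of $W$. Let $z_T\in T$ be the element whose components are all $-1$.

A character $\theta$ of $T$ in general position gives an irreducible Deligne--Lusztig representation $\tau(T,\theta)=\pm R_T^\theta$ of $\sG$ \cite{dl}. We call these representations \emph{regular}. We call $\pi$ regular if $\pi_f^{K(\fq)}$ contains one of them. For a set $\TT$ of irreducible representations of $\sG$, put $\mu(\TT)=I^{-1}\sum_{\tau\in\TT}(\dim\tau)^2$.

\begin{lem}\label{l:mass}
Choose a sign $c_T$ for each class of tori. For each $(e_1,e_2)\in\{\pm1\}^2$, the set of $\tau(T,\theta)$ with $\sgn T=e_1$ and $c_T\theta(z_T)=e_2$ has mass $\frac14+O(q^{-1})$. The nonregular members of $\FF(\fq)$ have weight $O(I/q)$.
\end{lem}

\begin{proof}
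A torus has $q^n+O(q^{n-1})$ characters. Half of them are trivial on $z_T$, and all but $O(q^{n-1})$ are in general position. Each $\tau(T,\theta)$ comes from $\#W_T$ characters and has dimension $q^{n^2}(1+O(q^{-1}))$. Also $I=q^{2n^2+n}(1+O(q^{-1}))$. The first assertion now follows from $\sum_T1/\#W_T=1$ and $\sum_T\sgn T/\#W_T=0$.

The members of $\Omega$ have bounded Casimir eigenvalues and minimal $K_\infty$-types in a finite set, so each contains a unit vector with bounded first derivatives. We may therefore fix $f_\infty\in C_c^\infty(G(F_\infty))$ with
\begin{equation}\label{e:finfty}
 \|\pi_\infty(f_\infty)\|_{\mathrm{HS}}\ge1\qquad(\pi_\infty\in\Omega).
\end{equation}
Let $\TT$ be the set of nonregular representations of $\sG$, and let $e_\TT$ be its central idempotent, viewed as a function on $K$. Since $f_\infty\otimes e_\TT$ is supported in a fixed compact set, the square of its Hilbert--Schmidt norm on $L^2([G])$ is $\ll\|e_\TT\|_2^2=\mu(\TT)I\ll I/q$. This bounds the weight of the nonregular $\pi$.
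\end{proof}

\subsection{The local root number}

\begin{lem}\label{l:root}
There are signs $c_T$, depending only on $\fq$ and the class of $T$, with the following property. Suppose that $\pi_\fq|_{K_\fq}$ contains $\tau(T,\theta)$, and let $\eta$ be a quadratic character of $F_\fq^\times$ of conductor $\fq^a$. Then $\pi_\fq\otimes\eta$ has $L$-factor $1$ and conductor $\fq^{2n}$, and
\[
 e(\pi_\fq,\eta)=c_T\,\theta(z_T)\,(\sgn T)^a.
\]
\end{lem}

\begin{proof}
First let $\eta=1$, and write $\theta_i$ and $\theta'_k$ for the components of $\theta$. By \cite{mp}, $\pi_\fq$ has cuspidal support $(\bigotimes_i\rho_i)\otimes\pi_0$. Here $\rho_i$ is a depth zero supercuspidal representation of $\GL_{a_i}$ of type $\theta_i$. The representation $\pi_0$ is compactly induced from the cuspidal representation of a hyperspecial subgroup attached to $(\theta'_k)$.

As $\theta$ is in general position, $\rho_i$ is not an unramified character. Thus the pair $\rho_i,\rho_i^\vee$ contributes the $L$-factor $1$, the conductor $\fq^{2a_i}$ and the sign $\theta_i(-1)$.

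The representation $\pi_0$ is generic \cite{dr}. By Savin \cite{sa} (see also \cite{ls}), its lift to the general linear group has the DeBacker--Reeder parameter $\bigoplus_k\operatorname{Ind}\xi_k$. Here $\xi_k$ is a tame character of $E^\times$, where $E/F_\fq$ is unramified of degree $2b_k$. On units it is given by $x\mapsto\theta'_k(\bar x^{1-q^{b_k}})$. Its restriction to the subfield $E_0$ of index $2$ is the nontrivial unramified quadratic character.

Twisting $\xi_k$ by the nontrivial unramified quadratic character of $E^\times$ negates its root number and makes it trivial on $E_0^\times$. By Fr\"ohlich and Queyrut \cite{fq}, the root number of the twist is its value at a unit of trace zero over $E_0$, namely $\theta_k'(-1)$. So $\operatorname{Ind}\xi_k$ has $L$-factor $1$, conductor $\fq^{2b_k}$, and root number $\theta'_k(-1)$ times a sign independent of $\theta$. Multiplicativity gives the lemma for $\eta=1$.

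In general we apply this case to $\pi_\fq\otimes\eta$, which contains $\tau(T,\theta\cdot(\eta\circ\nu))$. Let $U$ be the $(-1)$-eigenspace of $z_T$. Then $\nu(z_T)=\det U$. The space $U$ has dimension $2n$ and is split if and only if $\sgn T=1$. Hence $\eta(\nu(z_T))=\eta(-1)^n(\sgn T)^a$, as required.
\end{proof}

\section{\textbf{Orthogonality of Hecke eigenvalues}}

In this section and the next, $S$ is admissible, $\fq\notin S$, and sums over ideals run over those prime to $S$ and $\fq$.

\subsection{A key inequality}

\begin{prop}\label{p:orth}
Let $Y^2\le q^{2n+1}$. For any complex numbers $c(\fa)$, we have
\[
 \Big\|\sum_{\N\fa\le Y}\frac{c(\fa)\lambda_\pi(\fa)}{\N\fa^{1/2}}\Big\|^2
 \le C_\varepsilon\sum_{\N\fa\le Y}\frac{|c(\fa)|^2}{\N\fa^{1-\varepsilon}}
 +O_S\Big(\frac{Y^2}{q^{2n+1}}\max_{\N\fa\le Y}|c(\fa)|^2\Big),
\]
where $C_\varepsilon$ does not depend on $S$.
\end{prop}

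We deduce this from the following count.

\begin{lem}\label{l:count}
Let $\mathcal C\subset G(F_S)$ be compact and let $Y_1,Y_2\ge1$. Consider pairs of distinct elements $\gamma_1,\gamma_2\in G(F)\cap\mathcal C$ which lie in $K_\fq$, are congruent modulo $\fq$, and satisfy $\N\fa(\gamma_i)\le Y_i$. Their number is
\[
 \ll_{S,\mathcal C}\ \sum_{j=1}^n(Y_1Y_2)^{n+j}q^{-j(2n+1)}.
\]
\end{lem}

\subsection{Congruent pairs of Lagrangians}

\begin{proof}[Proof of Lemma \ref{l:count}]
Put $m=2n+1$. Let $\V=V\oplus V^-$, where $V^-$ is $V$ with the form negated, and let $H=\SO(\V)$. Choose a Witt basis $e_1,\dots,e_m,e_1^*,\dots,e_m^*$ of $L\oplus L$ such that the $e_i$ span the diagonal. By a \emph{Lagrangian} we mean an $H(F)$-translate of the diagonal. Two distinct Lagrangians meet in dimension $m-2j$ for some $1\le j\le n$.

The basis determines a standard maximal compact subgroup $\mathbf K$ of $H(\A)$ and standard $\mathbf K$-invariant norms on the exterior powers of each $\V_v$. Let $h\in H(\A)$. If $u$ is the exterior product of a basis of a Lagrangian $\Lambda$, we put
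\[
 \hgt_h(\Lambda)=\prod_v\|h_v^{-1}u\|_v.
\]
We say that $\Lambda_1$ and $\Lambda_2$ are $h$-congruent if the lattices $h_\fq^{-1}\Lambda_{i,\fq}\cap(L_\fq\oplus L_\fq)$ have the same reduction modulo $\fq$. Let $N_j(h;Y_1,Y_2)$ be the number of $h$-congruent pairs with $\dim(\Lambda_1\cap\Lambda_2)=m-2j$ and $\hgt_h(\Lambda_i)\le Y_i$. This is a function on $[H]$.

The graph of $\gamma\in G(F)\cap\mathcal C$ is a Lagrangian. By the Cartan decomposition at the places outside $S$, its height at $h=1$ is $\ll\N\fa(\gamma)$. Congruent elements of $K_\fq$ have congruent graphs. Both statements persist for $h\in\mathcal U\times\mathbf K^S$, where $\mathcal U$ is a fixed compact neighborhood of $1$ in $H(F_S)$. The image of this set in $[H]$ has positive measure independent of $\fq$. So it suffices to prove that
\begin{equation}\label{e:mean}
 \int_{[H]}N_j(h;Y_1,Y_2)\,dh\ll(Y_1Y_2)^{n+j}q^{-j(2n+1)}.
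\end{equation}
All integrands below are nonnegative, so we may unfold freely.

Let $U_0$ be the span of $e_1,\dots,e_{m-2j}$, and let $Q$ be its stabilizer. The Levi component of $Q$ is $\GL_{m-2j}\times H'$, where $H'=\SO(U_0^\perp/U_0)=\SO_{4j}$. The modulus character of $Q$ is $|\det|^{4j+(m-2j-1)}=|\det|^{2n+2j}$.

Since $H(F)$ is transitive on isotropic subspaces of dimension $m-2j$, the integral in \eqref{e:mean} equals the integral over $Q(F)\backslash H(\A)$ of the number of pairs with intersection $U_0$. Write $h=u\cdot(g,h')\cdot k$ by the Iwasawa decomposition, and put $t=|\det g|^{-1}$. For $\Lambda\supset U_0$ we have $\hgt_h(\Lambda)=t\hgt_{h'}(\Lambda/U_0)$. Two such Lagrangians are $h$-congruent if and only if their quotients by $U_0$ are $h'$-congruent. Hence the integral is a constant times
\begin{equation}\label{e:unfold}
 \int_0^\infty t^{2n+2j}M_j(Y_1/t,Y_2/t)\,\frac{dt}t.
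\end{equation}
Here $M_j(Z_1,Z_2)$ is the integral over $[H']$ of the number of transversal $h'$-congruent pairs with heights at most $Z_1$ and $Z_2$.

The transversal pairs form a single $H'(F)$-orbit. It contains the pair $(E,E^*)$ spanned by the remaining $e_i$ and $e_i^*$, whose stabilizer is $\GL_{2j}$. We unfold again and write $h'=g\,n(B)\,k$, with $g\in\GL_{2j}(\A)$ and $B$ an alternating matrix. In these coordinates the Haar measure is $dg\,dB\,dk$, and
\[
 \hgt_{h'}(E)=|\det g|^{-1},\qquad\hgt_{h'}(E^*)=|\det g|\,D(B).
\]
Here $D(B)=\prod_vD_v(B_v)$, and $D_v(B_v)\ge1$ is the norm of the vector of maximal minors of $(B_v\ \,1)$. The pair is $h'$-congruent if and only if $B_\fq$ is invertible and $B_\fq^{-1}\equiv0\bmod\fq$. In that case $D_\fq(B_\fq)=|\det B_\fq|\ge q^{2j}$. Integrating over $g$, we obtain
\[
 M_j(Z_1,Z_2)=\mathrm{const}\cdot\int_{B_\fq^{-1}\equiv0}\log^+\frac{Z_1Z_2}{D(B)}\,dB.
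\]
In particular $M_j$ vanishes unless $Z_1Z_2\ge q^{2j}$.

We now use $\log^+x\le x^{2j-1/2}$. The integral $\int D(B)^{-s}dB$ is the standard intertwining integral for the Siegel parabolic subgroup of $H'$, and it converges for $s>2j-1$. So at $s=2j-\frac12$ the places other than $\fq$ contribute $O(1)$. At $\fq$ we substitute $B'=B^{-1}$, for which $dB=|\det B'|^{1-2j}dB'$. The local integral becomes
\[
 \int_{B'\equiv0\bmod\fq}|\det B'|^{1/2}\,dB'\le q^{-j}\cdot q^{-j(2j-1)}=q^{-2j^2}.
\]
Thus $M_j(Z_1,Z_2)\ll(Z_1Z_2)^{2j-1/2}q^{-2j^2}$. Since $j\le n$, the integral \eqref{e:unfold} is
\[
 \ll(Y_1Y_2)^{2j-1/2}q^{-2j^2}\int_0^{\sqrt{Y_1Y_2}/q^j}t^{2n-2j+1}\,\frac{dt}t\ll(Y_1Y_2)^{n+j}q^{-j(2n+1)}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{p:orth}}

We may assume that $|c(\fa)|\le1$, and that $c(\fa)=0$ for $\N\fa>Y$. We first prove the inequality with $t_\pi$ in place of $\lambda_\pi$. Give each $K_v$ volume $1$. Let $f$ be the tensor product of the following functions:
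\begin{itemize}
\item the function $f_\infty$ of \eqref{e:finfty};
\item the characteristic function of $K_v$, for finite $v\in S$;
\item $I$ times the characteristic function of $\ker(K_\fq\to\sG)$;
\item $\sum_\fa c(\fa)\N\fa^{-n}T(\fa)$ at the remaining places.
\end{itemize}
Computing the Hilbert--Schmidt norm of $f$ on $L^2([G])$ in two ways gives
\[
 I\,\Big\|\sum_\fa\frac{c(\fa)t_\pi(\fa)}{\N\fa^{1/2}}\Big\|^2\le\iint\Big|\sum_{\gamma\in G(F)}f(x^{-1}\gamma y)\Big|^2dx\,dy.
\]
Since $G$ is anisotropic and $S$ is admissible, we may let $x$ and $y$ run over a fundamental domain $\mathfrak F\times K^S$, with $\mathfrak F\subset G(F_S)$ relatively compact.

Expand the square as a sum over $\gamma_1,\gamma_2$. The terms with $\gamma_1=\gamma_2$ give exactly $\operatorname{vol}([G])\|f\|_2^2$. By \eqref{e:triv}, this is $\ll I\sum|c(\fa)|^2\N\fa^{\varepsilon-1}$, uniformly in $S$.

A term with $\gamma_1\ne\gamma_2$ vanishes unless both elements lie in a fixed compact subset of $G(F_S)$. Its integral over $K_\fq\times K_\fq$ is $I$ if $\gamma_1$ and $\gamma_2$ are congruent elements of $K_\fq$, and is $0$ otherwise. Such a term is therefore $\ll_SI(\N\fa(\gamma_1)\N\fa(\gamma_2))^{-n}$. Let $Y_1,Y_2\le2Y$ run over powers of $2$. By Lemma \ref{l:count}, these terms contribute
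\[
 \ll_SI\sum_{Y_1,Y_2}\sum_{j=1}^n\Big(\frac{Y_1Y_2}{q^{2n+1}}\Big)^j\ll I\,\frac{Y^2}{q^{2n+1}}.
\]

To pass to $\lambda_\pi$, we use \eqref{e:hecke} and the triangle inequality:
\[
 \Big\|\sum_\fa\frac{c(\fa)\lambda_\pi(\fa)}{\N\fa^{1/2}}\Big\|\le\sum_\fe\frac{b(\fe)}{\N\fe}\Big\|\sum_\fb\frac{c(\fb\fe^2)t_\pi(\fb)}{\N\fb^{1/2}}\Big\|.
\]
We have $\sum_\fb|c(\fb\fe^2)|^2\N\fb^{\varepsilon-1}\le\N\fe^{2-2\varepsilon}\sum_\fa|c(\fa)|^2\N\fa^{\varepsilon-1}$. Since $\sum b(\fe)\N\fe^{-\varepsilon}$ is bounded independently of $S$, the proposition follows.\qed

\section{\textbf{Averaging over quadratic twists}}

In this section we prove Theorem \ref{t:twist}. Implied constants may now depend on $S$.

\subsection{The family of characters}\label{ss:family}

Take $S\supset\Sigma$ so large that every collection $(\eta_v)_{v\in\Sigma}$ comes from a quadratic Hecke character unramified outside $S$. The square root of a generator of $\fq\mathcal O_S$ defines a character which is ramified at $\fq$ and at no other place outside $S$. Hence every choice of $(\eta_v)$ and $a$ is realized by a quadratic character $\chi_0$ unramified outside $S\cup\{\fq\}$. There are $O(1)$ such $\chi_0$.

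Choose a modulus $\fm$ supported on $S$ such that every $d\equiv1\pmod{{}^\times\fm}$ is a square in $F_v$ for all $v\in S$. Let $\DD$ be the set of squarefree ideals $\fd$, prime to $S$ and $\fq$, which have such a generator $d$. Let $\chi_\fd$ be the character of $F(\sqrt d)/F$. It has conductor $\fd$ and is trivial on $F_v^\times$ for $v\in S$. For $X>1$ and $\phi\in C_c^\infty((1,2))$, put
\[
 A(\fa,\phi)=X^{-1}\sum_{\fd\in\DD}\chi_\fd(\fa)\phi(\N\fd/X).
\]
Let $\rho(\fa)=\prod_{\fp\mid\fa}(1+\N\fp^{-1})^{-1}$ if $\fa$ is a square, and $\rho(\fa)=0$ otherwise. The next estimate is standard, and we prove it in Appendix \ref{a:char}.

\begin{lem}\label{l:char}
There is a constant $c_\fq\asymp1$ such that $E(\fa,\phi)=A(\fa,\phi)-c_\fq\rho(\fa)\int\phi$ satisfies
\[
 E(\fa,\phi)\ll\|\phi\|_{C^k},\qquad\sum_{\N\fa\le Y}\frac{|E(\fa,\phi)|^2}{\N\fa}\ll X^{-1/4}(XY)^\varepsilon\|\phi\|_{C^k}^2,
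\]
where $k$ depends only on $F$.
\end{lem}

Put $\kappa'=\min(\frac\kappa2,\frac1{4n})$ and
\[
 X=q^{\kappa'},\qquad Z=(qX)^n,\qquad Y=Zq^{1/8},\qquad\sigma=\frac{\kappa'}{16(n+1)}.
\]
Then
\begin{equation}\label{e:param}
 Y^2q^{-2n-1}\le q^{-1/4}\le X^{-1/4},\qquad Y^{2\sigma}\le X^{1/8}.
\end{equation}

\subsection{The factors at $S$}

Fix $\chi_0$. Let $\pi\in\FF(\fq)$ be regular, and let $\fd\in\DD$ with $X<\N\fd<2X$. By \S\ref{ss:local} and Lemma \ref{l:root}, the root number $\epsilon$ of $\pi\otimes\chi_0\chi_\fd$ does not depend on $\fd$. Its conductor is $C_\pi(q\N\fd)^{2n}$, with $C_\pi\asymp1$ independent of $\fd$. Put
\[
 L_S(z)=C_\pi^{z/2}\prod_{v\in S}L(\tfrac12+z,\pi_v\otimes\chi_{0,v}),
\]
and, for large $\Re z$,
\[
 \Lambda_\fd(z)=(q\N\fd)^{nz}L_S(z)\sum_\fa\frac{\lambda_\pi(\fa)\chi_0(\fa)\chi_\fd(\fa)}{\N\fa^{1/2+z}}.
\]
This is $L(\frac12+z,\pi\otimes\chi_0\chi_\fd)$ times an exponential. By Lemma \ref{l:entire} it is entire and bounded in vertical strips, and $\Lambda_\fd(-z)=\epsilon\Lambda_\fd(z)$.

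As we make no temperedness assumption, $L_S$ may have poles near $0$ or to the right of it. The next lemma removes all poles except those very close to $0$.

\begin{lem}\label{l:reg}
There are a monic polynomial $p$ of bounded degree, with all its roots in $|z|\le\sigma/2$, and an even entire function $\Phi$, rapidly decreasing in vertical strips, with the following property. The function $h=p\,\Phi L_S$ is holomorphic for $\Re z\ge-\sigma$ and satisfies $h(0)=1$. In each vertical strip of that half-plane, $h(z)\ll e^{-|\Im z|^2/2}$ uniformly in $\pi$.
\end{lem}

\begin{proof}
The archimedean factors are products of gamma functions with bounded shifts. By applying $\Gamma(s+1)=s\Gamma(s)$ a fixed large number of times, we may write $L_S=\Gamma_\pi/P$. Here $\Gamma_\pi$ is holomorphic for $\Re z\ge-1$ and uniformly bounded in vertical strips there, and $|\Gamma_\pi(0)|\asymp1$. The function $P$ is the product of the reciprocal finite factors and a monic polynomial with bounded degree and roots.

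By \S\ref{ss:local}, $P$ lies in a compact family of nonzero entire functions of uniformly polynomial growth in vertical strips. Let $p$ be the monic polynomial formed from the zeros of $P$ in $|z|\le\sigma/2$, and put $P_1=P/p$. By compactness and Hurwitz's theorem, $\deg p$ is bounded and $|P_1(0)|\asymp1$. Take $\Phi(z)=cP_1(z)P_1(-z)e^{z^2}$. Then $h(z)=c\,\Gamma_\pi(z)P_1(-z)e^{z^2}$, and we choose $c$ so that $h(0)=1$.
\end{proof}

The remaining poles will be cancelled by the weight on $\fd$. Fix $\phi_0\in C_c^\infty((1,2))$ with integral $1$, and put $\Psi(z)=\int\phi_0(x)x^{nz}dx$. Let $\partial\phi=-(x\phi)'/n$ and $\phi_\pi=p(\partial)\phi_0$. Integration by parts gives
\begin{equation}\label{e:weight}
 \int\phi_\pi(x)x^{nz}\,dx=p(z)\Psi(z).
\end{equation}

\subsection{Proof of Theorem \ref{t:twist}}

Let $\mathcal B(\chi_0)$ be the set of regular $\pi\in\FF(\fq)$ such that $\Lambda_\fd$ vanishes to order at least $2$ at $0$ for every $\fd\in\DD$ with $X<\N\fd<2X$. For large $q$, a regular $\pi$ which violates the theorem lies in some $\mathcal B(\chi_0)$. Put
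\[
 D_\pi(z)=\sum_{\N\fa\le Y}\frac{\lambda_\pi(\fa)\rho(\fa)}{\N\fa^{1/2+z}}.
\]
We shall show that $D_\pi(0)$ is small on most of $\mathcal B(\chi_0)$ and close to $1$ on most of $\FF(\fq)$.

Let $\pi\in\mathcal B(\chi_0)$. Put $j=1$ if $\epsilon=1$, and $j=2$ if $\epsilon=-1$. Then $\Lambda_\fd(z)\Phi(z)z^{-j}$ is entire and odd, so its integral over any vertical line is zero. Summing over $\fd$ with the weights $X^{-1}\phi_\pi(\N\fd/X)$, we find, for large $c$, that
\[
 \sum_\fa\frac{\lambda_\pi(\fa)\chi_0(\fa)}{\N\fa^{1/2}}\int_{(c)}\frac{h(z)}{p(z)}\Big(\frac Z{\N\fa}\Big)^zA(\fa,x^{nz}\phi_\pi)\,\frac{dz}{z^j}=0.
\]
By \eqref{e:triv}, the terms with $\N\fa>Y$ contribute $O(q^{-1})$ when $c$ is large enough. In the other terms we move the contour to $\Re z=\sigma$, where $|p(z)|\gg1$. By \eqref{e:weight} and the definition of $E$, we obtain
\begin{equation}\label{e:main}
 \int_{(\sigma)}h(z)\Psi(z)Z^zD_\pi(z)\,\frac{dz}{z^j}\ll q^{-1}+R_1(\pi),
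\end{equation}
where
\[
 R_1(\pi)=Z^\sigma\sum_{l\le l_0}\int_{(\sigma)}e^{-|\Im z|^2/2}\Big|\sum_{\N\fa\le Y}\frac{\lambda_\pi(\fa)\chi_0(\fa)E(\fa,x^{nz}\partial^l\phi_0)}{\N\fa^{1/2+z}}\Big|\,|dz|
\]
and $l_0$ is a bound for $\deg p$. The inner sum depends on $\pi$ only through $\lambda_\pi$. So Minkowski's inequality, Proposition \ref{p:orth}, Lemma \ref{l:char} and \eqref{e:param} give
\[
 \|R_1\|^2\ll Z^{2\sigma}X^{-1/4}q^\varepsilon\le X^{-1/8}q^\varepsilon.
\]

Now move the contour in \eqref{e:main} to $\Re z=-\sigma$. The new integral is $O(R_2(\pi))$, where
\[
 R_2(\pi)=Z^{-\sigma}\int_{(-\sigma)}e^{-|\Im z|^2/2}|D_\pi(z)|\,|dz|.
\]
Since $\rho$ is supported on squares, Proposition \ref{p:orth} and \eqref{e:param} give $\|R_2\|\ll Z^{-\sigma}$ and $\|D_\pi'(0)\|\ll1$. The residue at $0$ is $D_\pi(0)$ if $j=1$, and $D_\pi(0)(\log Z+O(1))+D_\pi'(0)$ if $j=2$. In both cases
\[
 |D_\pi(0)|\ll q^{-1}+R_1(\pi)+R_2(\pi)+\frac{|D_\pi'(0)|}{\log q}\qquad(\pi\in\mathcal B(\chi_0)).
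\]
The right side has norm $o(1)$. Hence $|D_\pi(0)|\le\frac12$ on $\bigcup_{\chi_0}\mathcal B(\chi_0)$, outside a set of weight $o(I)$.

On the other hand, Proposition \ref{p:orth} with $\varepsilon=\frac14$ gives
\[
 \|D_\pi(0)-1\|^2\le C_{1/4}\,\delta_S+o(1),\qquad\delta_S=\sum_{\fe\ne(1),\ (\fe,S)=1}\N\fe^{-3/2}.
\]
Together with Lemma \ref{l:mass}, this shows that the $\pi$ which violate the theorem have weight at most $(4C_{1/4}\delta_S+o(1))I$. Neither this set of $\pi$ nor $C_{1/4}$ depends on $S$, and $\delta_S\to0$ as $S$ grows. The theorem follows.\qed

\begin{proof}[Proof of Corollary \ref{c:wald}]
Let $\Sigma$ contain the archimedean places and those which are not good. For regular $\pi$, \eqref{e:sign} and Lemma \ref{l:root} show that the root number of $\pi\otimes\chi$ depends only on $(\chi_v)_{v\in\Sigma}$ and on whether $\chi$ is ramified at $\fq$. So each root number which occurs is attained by a twist of central order at most $1$, and the root number determines the parity of the order. The twist found above is ramified at the primes dividing $\fd$. The assertion on theta lifts therefore follows from Lemma \ref{l:entire} and Theorem \ref{t:yam}.
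\end{proof}

\section{\textbf{Totally geodesic cycles}}

In this section we prove Theorem \ref{t:geo}, keeping the assumptions of \S\ref{ss:intro-geo}.

\subsection{The middle cohomology}

The group $\SO(2n,1)^0$ has two discrete series representations $D^\pm$ with the infinitesimal character of the trivial representation. Their $\SO(2n)$-types have highest weights $(k,1,\dots,1,\pm1)$ with $k\ge1$. They are the only irreducible unitary representations with cohomology in degree $n$ \cite[Chapter VI]{bw}. Both induce to the same irreducible representation $D$ of $\SO(2n,1)$. By Matsushima's formula,
\[
 \HH=\varinjlim_KH^n(X_K,\C)=\bigoplus_\pi\HH[\pi],\qquad\HH[\pi]=\operatorname{Hom}(\pi,\mathcal A(G))\otimes\pi_f\otimes(\ell_+\oplus\ell_-).
\]
Here $\pi$ runs over the representations with $\pi_\infty=D\otimes\mathbf1$, and $\ell_\pm$ are lines on which $K_\infty/K_\infty^0$ acts by its two characters. We take $\Omega=\{D\otimes\mathbf1\}$. Then $\dim\HH[\pi]^{K(\fq)}=2w(\pi)$. Note that $\pi_\infty$ is unchanged by quadratic twists.

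Let $\NN\subset\HH$ be the space of classes which vanish on all geodesic cycles. Geodesic cycles can be pushed forward and lifted along finite covers, so $\NN$ is well defined and
\[
 1-r(K)=\dim\NN^K/\dim\HH^K.
\]
The group $G(\A_f)\times K_\infty/K_\infty^0$ acts by isometries, so it preserves $\NN$. Multiplication by $\chi\circ\nu$ also preserves $\NN$, because geodesic cycles are connected.

\subsection{Periods and central values}

The first part of the next proof follows the local argument of \cite{bmm}. The separation of connected cycles by characters in the second part is as in \cite{bsv}.

\begin{prop}\label{p:period}
\begin{enumerate}
\item Suppose that, for each quadratic character $\eta$ of $F_{v_0}^\times$, there is a quadratic Hecke character $\chi$ with $\chi_{v_0}=\eta$ and $L(\frac12,\pi\otimes\chi)\ne0$. Then $\HH[\pi]\cap\NN=0$.
\item Suppose that $\epsilon(\frac12,\pi\otimes\chi)=-1$ for all quadratic $\chi$, or more generally that $L(\frac12,\pi\otimes\chi)=0$ for all quadratic $\chi$. Then $\HH[\pi]\subset\NN$.
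\end{enumerate}
\end{prop}

\begin{proof}
Every $\OO(2n)$-type of $D$ has a Young diagram with $n$ rows, whereas those in $\mathcal S(V_{v_0}^j)$ have at most $j$ rows. Hence $\Theta_j(\pi\otimes\chi)=0$ for $j<n$, and Theorem \ref{t:yam} applies to every realization of every twist of $\pi$.

(1) Consider an extension of $D$ to $\OO(2n,1)$ which occurs in the theta correspondence with $\Mp_{2n}(\mathbb R)$. Its $\OO(2n)\times\OO(1)$-types are $[k,1^{n-1}]\otimes\sgn^e$ with $e\in\{0,1\}$, and such a type has degree $k+n-1+e$ in the Fock model. The type with $k=1$ has minimal degree. By Howe \cite[\S4]{ho}, it occurs in the joint harmonics, which forces $e=0$. Moreover, its joint harmonics generate the full local theta lift.

These harmonics are spanned by the $n\times n$ minors $\Delta_J$ of a $2n\times n$ matrix of variables. Let $(d_J)$ be the corresponding basis of the type $\wedge^n$ in $D$. We conclude that the $\SO(2n,1)$-coinvariants of the tensor product of the Fock model with $D$ are generated, under the metaplectic Lie algebra, by $\sum_J\Delta_J\otimes d_J$. At the definite places the coinvariants are likewise generated by the Gaussian.

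In the Fock model, the Kudla--Millson form is a multiple of $\sum_J\Delta_J\,\omega_J$, where the $\omega_J$ are the standard $n$-forms \cite{km}. The Hodge dual of $\sum_Jd_J\,\omega_J$ spans one of the lines $\ell_\pm$, and we choose the notation so that it is $\ell_+$.

Let $\pi'\subset\mathcal A(G)$ be irreducible, with $\pi'_\infty\in\Omega$ and $L(\frac12,\pi')\ne0$. Then $\Theta_n(\pi')$ is nonzero and cuspidal. By the generation statement, some class $\alpha\in\pi'_f\otimes\ell_+$ has nonzero pairing with a Kudla--Millson theta form. By \cite{km}, this pairing is a holomorphic Hilbert--Siegel modular form, and its totally positive Fourier coefficients are linear combinations of integrals of $\alpha$ over geodesic cycles. Being cuspidal, it has no other coefficients. Hence $\pi'_f\otimes\ell_+\not\subset\NN$.

If $\HH[\pi]\cap\NN\ne0$, then $\NN$ contains $\pi_f\otimes\ell_+$ or $\pi_f\otimes\ell_-$ for some realization of $\pi$. Multiplication by $\chi\circ\nu$ exchanges the two lines exactly when $\chi_{v_0}$ is nontrivial. By hypothesis, $\NN$ then contains $(\pi\otimes\chi)_f\otimes\ell_+$ for some $\chi$ with $L(\frac12,\pi\otimes\chi)\ne0$. This is a contradiction.

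(2) A geodesic cycle comes from a real subspace $U\subset V_{v_0}$ of signature $(n,1)$ and a subgroup $\Gamma\subset G(F)$ acting cocompactly on its hyperbolic space. By the Borel density theorem, $U$ is an absolutely irreducible $\Gamma$-module. Since $\dim U>\frac12\dim V$, the space $U_\C$ is the only irreducible submodule of $V_\C$ of its dimension. It is therefore stable under $\operatorname{Aut}(\C/F)$, so $U$ is defined over $F$.

By strong approximation, the integral of a class in $\HH[\pi]$ over the cycle is a multiple of $\int_{[\Spin(U)]}\varphi(h)\,dh$, for some $\pi$-isotypic automorphic form $\varphi$. We must show that all such integrals vanish.

By Theorem \ref{t:yam}, $\Theta_n(\pi\otimes\chi)=0$ for every $\chi$ and every realization. Let $x\in V^n$ be a basis of $U^\perp$. By Witt's theorem, the Fourier coefficient of the lift indexed by the Gram matrix of $x$ is
\[
 \int_{\SO(U)(\A)\backslash G(\A)}f(g^{-1}x)\int_{[\SO(U)]}\varphi(hg)\chi(\nu(hg))\,dh\,dg.
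\]
This vanishes for all $f$, and the orbit of $x$ is closed. So the inner integral vanishes identically.

The spinor norm identifies the quotient of $\SO(U)(\A)$ by $\SO(U)(F)$ and the image of $\Spin(U)(\A)$ with a closed subgroup of $\A^\times/F^\times\A^{\times2}$ \cite[101:8]{om}. Hence the $\chi\circ\nu$ exhaust the characters of this compact abelian quotient. Fourier inversion on it shows that the periods over $[\Spin(U)]$ vanish.
\end{proof}

\subsection{Distribution of types}

As $q\to\infty$, the injectivity radius of $X_{K(\fq)}$ tends to infinity. Hence its Betti numbers in degrees other than $n$ are $o(I)$ \cite{dw,abb}. By the Gauss--Bonnet formula, the orbifold Euler characteristic $\chi(X_K)$ is nonzero. Therefore
\begin{equation}\label{e:betti}
 \dim\HH^{K(\fq)}=(|\chi(X_K)|+o(1))I.
\end{equation}

\begin{lem}\label{l:types}
For any set $\TT$ of irreducible representations of $\sG$, the $\TT$-isotypic part of $\HH^{K(\fq)}$ has dimension $(\mu(\TT)+o(1))\dim\HH^{K(\fq)}$.
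\end{lem}

\begin{proof}
Fix a triangulation of $X_K$ whose isotropy groups are constant on open simplices, and lift it to $X_{K(\fq)}$. For large $q$, a simplex with isotropy group $\Gamma$ contributes the module $\C[\sG/\Gamma]$ to the cochain complex. The $\TT$-isotypic part of this module has dimension
\[
 \frac1{\#\Gamma}\sum_{s\in\Gamma}\sum_{\tau\in\TT}\dim\tau\cdot\operatorname{tr}\tau(s).
\]
For $s=1$ the inner sum is $\mu(\TT)I$. For $s\ne1$ it is at most $(I\cdot\#Z_\sG(s))^{1/2}$ in absolute value, by the Cauchy--Schwarz inequality. This is $o(I)$, since $s$ is a noncentral semisimple element. Hence the $\TT$-isotypic part of the complex has Euler characteristic $(\mu(\TT)\chi(X_K)+o(1))I$. The cohomology in degrees other than $n$ contributes $o(I)$, and the lemma follows from \eqref{e:betti}.
\end{proof}

\subsection{Proof of Theorem \ref{t:geo}}

Let $\Sigma$ consist of the archimedean places and those which are not good. Call $\pi\in\FF(\fq)$ \emph{typical} if it is regular and has the property in Theorem \ref{t:twist}. By \eqref{e:betti}, the other $\pi$ account for a proportion $o(1)$ of $\HH^{K(\fq)}$. As in the proof of Corollary \ref{c:wald}, Proposition \ref{p:period}(1) gives the following criterion.
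\begin{itemize}
\item[$(*)$] Suppose that $\pi$ is typical and that, for each of the two choices of $\chi_{v_0}$, some twist $\pi\otimes\chi$ has root number $+1$. Then $\HH[\pi]\cap\NN=0$.
\end{itemize}

(1) Let $n$ be odd, and let $v_1\ne v_0$ be a real place. Since $\pi_{v_1}\otimes\sgn=\pi_{v_1}$, we have $e(\pi_{v_1},\sgn)=-e(\pi_{v_1},1)$. So we can change the sign in \eqref{e:sign} without changing $\chi_{v_0}$. Thus $(*)$ applies to every typical $\pi$, and $r(K(\fq))\to1$.

(2) Let $n$ be even, and let every finite place be good. The product $\epsilon_\infty$ of the archimedean factors in \eqref{e:sign} depends on neither $\pi$ nor $\chi$. Suppose that $\pi_f^{K(\fq)}$ contains $\tau(T,\theta)$ and that $\chi_\fq$ has conductor $\fq^a$. By Lemma \ref{l:root},
\[
 \epsilon(\tfrac12,\pi\otimes\chi)=\epsilon_\infty c_T\theta(z_T)(\sgn T)^a.
\]
Let $\TT_0$ be the set of $\tau(T,\theta)$ with $\sgn T=1$ and $\epsilon_\infty c_T\theta(z_T)=-1$. By Proposition \ref{p:period}(2), the $\TT_0$-isotypic part of $\HH^{K(\fq)}$ lies in $\NN$. If a typical $\pi$ contains a regular type outside $\TT_0$, then $(*)$ applies to it. By Lemmas \ref{l:mass} and \ref{l:types}, the nonregular types are negligible and
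\[
 1-r(K(\fq))=\mu(\TT_0)+o(1)=\tfrac14+o(1).
\]

(3) It suffices to show that every neat $K$ contains open subgroups of product form for which $r$ is arbitrarily close to $1$. Fix distinct large good primes $\fq_1,\dots,\fq_k$, and put $K'=\bigcap_iK(\fq_i)$. We apply the above to $K'$, so that $\fq_i\in\Sigma$.

By Lemma \ref{l:root}, if some $\pi_{\fq_i}$ contains a type $\tau(T,\theta)$ with $\sgn T=-1$, then $e(\pi_{\fq_i},\cdot)$ takes both signs. So $(*)$ applies to every typical $\pi$ with this property. By Lemma \ref{l:mass}, these types have mass at least $\frac13$ at each $\fq_i$.

The group $K/K'=\prod_i\SO_{2n+1}(\F_{q_i})$ acts freely on $X_{K'(\fq)}$. The alternating sum of the cohomology groups is therefore a multiple of its regular representation. It follows that the part of $\HH^{K'(\fq)}$ with no such type at any $\fq_i$ has relative dimension at most $(\frac23)^k+o(1)$. Thus
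\[
 \liminf_{q\to\infty}r(K'(\fq))\ge1-(\tfrac23)^k.
\]
Since $k$ is arbitrary, this completes the proof.\qed

\appendix

\section{\textbf{Character sums}}\label{a:char}

We prove Lemma \ref{l:char}. The bound for $E(\fa,\phi)$ itself is trivial. Let $x$ generate $\fa\mathcal O_S$, with $x$ a square if $\fa$ is a square. Let $\chi^x$ be the character of $F(\sqrt x)/F$, viewed as a character of ideals prime to $S$ and $\fa$, and extended by zero. By Hilbert reciprocity, $\chi_\fd(\fa)=\chi^x(\fd)$ for $\fd\in\DD$.

We detect the ray class condition on $\fd$ by the ray class characters $\xi$ modulo $\fm$. The Dirichlet series $\sum_{\fd\in\DD}\chi_\fd(\fa)\N\fd^{-s}$ is then the average over $\xi$ of
\[
 L(s,\xi\chi^x)/L(2s,\xi^2),
\]
with the Euler factors at $S$, $\fq$ and $\fa$ removed. It has a pole at $s=1$ only if $\fa$ is a square, and then the residue is $c_\fq\rho(\fa)$ with $c_\fq\asymp1$. Mellin inversion on $\Re s=\frac12+\varepsilon$ and the convexity bound give
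\[
 E(\fa,\phi)\ll X^{-1/2+\varepsilon}\N\fa^{1/4+\varepsilon}\|\phi\|_{C^k}.
\]
This gives the required bound for the part of the sum with $\N\fa\le X^{3/2}$.

In the remaining range, $\sum\rho(\fa)^2/\N\fa\ll X^{-3/4}$, so we may replace $E$ by $A$. For $B\ge X^{3/2}$, majorize the condition $B<\N\fa\le2B$ by a smooth weight and expand the square. If $\fd\ne\fd'$, then $\chi_\fd\chi_{\fd'}$ is a nontrivial character whose modulus has norm $O(X^2)$. The convexity bound therefore gives
\[
 \sum_{B<\N\fa\le2B}\frac{|A(\fa,\phi)|^2}{\N\fa}\ll\Big(\frac1X+\frac{X^{1/2}}{B^{1/2}}\Big)(XB)^\varepsilon\|\phi\|_\infty^2\ll X^{-1/4}(XB)^\varepsilon\|\phi\|_\infty^2.
\]
Summing over dyadic $B\le Y$ proves the lemma.\qed

\end{document}
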